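\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Absolutely Continuous Spectrum and Entanglement]{Absolutely Continuous Spectrum and the Landau--Widom Law for Sturm--Liouville Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectral projection $\chi_{(-\infty,E]}(H)$ of a Sturm--Liouville operator or a Jacobi matrix, compressed to a long interval. The coefficients are only assumed to be bounded and uniformly elliptic. We prove that the Landau--Widom eigenvalue asymptotics hold for almost every $E$ in the absolutely continuous spectrum of multiplicity two. The entanglement entropy of the corresponding Fermi gas is then asymptotic to $\frac13\log L$, and it grows logarithmically at almost every $E$ in the absolutely continuous spectrum of any multiplicity. For ergodic Schr\"odinger operators we obtain a dichotomy at almost every energy: the entropy is asymptotic to $\frac13\log L$ if the Lyapunov exponent vanishes, and it is bounded in probability otherwise.
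\end{abstract}

\maketitle

\section{Introduction}

In \cite{CGK} Celiz, Gr\"ochenig and Klotz computed the reproducing kernel of the spectral subspaces of $\phi\mapsto-(p\phi')'$ for a step function $p$. These subspaces are a model of variable bandwidth \cite{GK}. The computation uses two solutions, one square integrable to the right and one to the left, which are propagated by transfer matrices in $SU(1,1)$. Wronskian identities show that the medium enters the spectral measure through a single function $\kappa$, which can be read off at any point of the line. From this the authors obtain the trace of the spectral projection on long intervals, and hence the critical density for sampling.

We turn to a different question, which concerns the distribution of the eigenvalues behind this trace. Let $H$ be one of the self-adjoint operators
\begin{align}
H\phi&=-(p\phi')'+V\phi &&\text{on }L^2(\bR),\tag{C}\\
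H\phi(n)&=-p(n)\phi(n+1)-p(n-1)\phi(n-1)+V(n)\phi(n)&&\text{on }\ell^2(\bZ),\tag{D}
\end{align}
where $p>0$ and $V$ are real and measurable, and $p$, $1/p$, $V$ are bounded. For $E\in\bR$ and a bounded interval $I$ set
\[
P=\chi_{(-\infty,E]}(H),\qquad K_I=\chi_IP\chi_I .
\]
We call $f\in C[0,1]$ \emph{admissible} if $|f(t)|\le C(t(1-t))^\alpha$ for some $C>0$ and $\alpha\in(0,1]$. The main example is $h(t)=-t\log t-(1-t)\log(1-t)$. The number
\[
S(I)=\tr h(K_I)
\]
is the entanglement entropy of $I$ in the ground state of free fermions with Hamiltonian $H$ and Fermi energy $E$. The R\'enyi entropies and the variance of the particle number also come from admissible functions.

For $H=-d^2/dx^2$ and $E>0$ the operator $K_I$ is the classical time and band limiting operator, and
\begin{equation}\label{LW}
\tr f(K_{(-L,L]})=\frac{\log L}{\pi^2}\int_0^1\frac{f(t)}{t(1-t)}\,dt+o(\log L).
\end{equation}
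This is the law of Landau and Widom \cite{LW}; for entropies see \cite{JK,LSS}. It gives $S((-L,L])\sim\frac13\log L$, which is called an enhanced area law. Pfirsch and Sobolev \cite{PfS} extended \eqref{LW} to smooth periodic potentials. M\"uller and Schulte \cite{MS1,MS2} treated compactly supported potentials, in all dimensions. In the opposite direction, the entropy stays bounded under suitable localization hypotheses \cite{PSl,EPS,PSh}.

These results raise the question of how the growth of $S$ is tied to the spectral type at $E$; see \cite{MPS,MS1}. M\"uller, Pastur and Schulte \cite{MPS} showed that absolutely continuous spectrum is not necessary for logarithmic growth. To our knowledge it has remained open whether it is sufficient, even for a lower bound. The proofs for periodic and compactly supported potentials use Bloch waves or a limiting absorption principle. Neither is available in general: the spectrum may be a Cantor set, and all nontrivial solutions may be unbounded at almost every energy in it \cite{Av}.

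In this paper we prove that absolutely continuous spectrum is sufficient, and we find the exact coefficient. Let $m_\pm$ be the Weyl functions of the two half-lines at the point $0$, and let $\Sigma_\pm$ be the set of energies at which $m_\pm(E+i0)$ exists and is not real. Then $\Sigma_+\cup\Sigma_-$ is an essential support of the absolutely continuous spectrum of $H$, and $\Sigma_+\cap\Sigma_-$ is its part of multiplicity two. The transmission probability is
\[
\cT(E)=\frac{4\im m_+\im m_-}{|m_++m_-|^2}(E+i0)\in[0,1].
\]
For $\cT\in[0,1]$ and $\xi\ge0$ let $t_\xi\in[0,\frac12]$ solve $t_\xi(1-t_\xi)=\cT/(4\cosh^2\pi\xi)$, and put
\[
\cA_f(\cT)=\frac1\pi\int_0^\infty\big(f(t_\xi)+f(1-t_\xi)\big)\,d\xi .
\]
A substitution gives $\cA_f(1)=\frac1{2\pi^2}\int_0^1\frac{f(t)}{t(1-t)}\,dt$. In particular $\cA_h(1)=\frac16$.

\begin{thm}\label{main}
Let $H$ be as in {\rm(C)} or {\rm(D)}. For Lebesgue almost every $E$ and every admissible $f$ the following statements hold as $L\to\infty$.
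\begin{enumerate}
\item If $E\in\Sigma_+\cap\Sigma_-$, then \eqref{LW} holds. In particular, $S((-L,L])\sim\frac13\log L$.
\item If $E\in\Sigma_+$, then
\[
\tr f(K_{(0,L]})=\big(\cA_f(1)+\cA_f(\cT(E))\big)\log L+o(\log L).
\]
\item If $E\in\Sigma_+\cup\Sigma_-$, then $\liminf S((-L,L])/\log L\ge\frac16$.
\item Whatever the spectral type, $\tr f(K_{(-L,L]})=O(\log L)$.
\end{enumerate}
\end{thm}

For example, (1) applies to almost every $E>0$ when $p=1$ and $V\in L^2\cap L^\infty(\bR)$, by \cite{DK}. If we squeeze $\chi_{(\varepsilon,1]}(t)-t$ between admissible functions, (1) shows that the number of eigenvalues of $K_{(-L,L]}$ above $\varepsilon\in(0,1)$ is
\[
\tr K_{(-L,L]}+\frac1{\pi^2}\log\frac{1-\varepsilon}{\varepsilon}\,\log L+o(\log L).
\]
The coefficient $\cA_f(\cT)$ in (2) is known in the physics literature for a single defect \cite{EP,CMV}. For the step functions of \cite{CGK} no positive energy is exceptional, and $\cT$ is a constant multiple of $1/\kappa$ (Proposition~\ref{step}).

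Our second result concerns ergodic Schr\"odinger operators on $\bX=\bR$ or $\bZ$. Here $p=1$ and $V_\omega(x)=v(\sigma^x\omega)$, where $\sigma$ is an ergodic action of $\bX$ on a probability space and $v$ is bounded and measurable. We write $\gamma(E)$ for the Lyapunov exponent.

\begin{thm}[Dichotomy for ergodic operators]\label{erg}
For Lebesgue almost every $E$ and every admissible $f$ the following holds.
\begin{enumerate}
\item If $\gamma(E)=0$, then almost surely \eqref{LW} holds, and it also holds with $(0,L]$ in place of $(-L,L]$.
\item If $\gamma(E)>0$, then $\sup_I\mathbb{P}\big(|\tr f(K_I)|>\lambda\big)\to0$ as $\lambda\to\infty$, where $I$ runs over all bounded intervals.
\end{enumerate}
\end{thm}

Part (1) covers the subcritical almost Mathieu operator at almost every energy of its spectrum. Part (2) needs no localization hypothesis, but it gives a bound in probability, whereas \cite{PSl,EPS,PSh} bound the expectation.

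The proof treats each endpoint of $I$ separately. The resolvent across an endpoint has rank one, so all traces can be written in terms of the two Weyl functions at that point. The main difficulty is that the endpoint moves with $L$, and we have no control of the solutions there. Like the function $\kappa$ of \cite{CGK}, the transmission probability at real energies does not depend on where it is computed, so it can be evaluated at the origin. A comparison with a medium that is constant on one half-line then shows that a distant endpoint reflects almost nothing on all relevant scales.

Several tools have earlier sources. The harmonic measure argument in Proposition~\ref{moving} is a local form of an idea of Breimesser and Pearson \cite{BP}; see also Remling \cite{Re}. Constant Weyl functions serve as local models for Christoffel--Darboux kernels in \cite{ELS}. A logarithm arises from the Carleman operator in a similar way in work on the orthogonality catastrophe \cite{GKMO,FP}. Lemma~\ref{octave} is in the spirit of the low rank approximations in \cite{BT}.

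\subsection{Organization}
Section~\ref{sec2} collects the facts from Weyl theory that we need. In Section~\ref{sec3} we estimate the spectral projection across a point and compute its traces when the Weyl functions vary slowly. Section~\ref{sec4} treats a fixed endpoint and piecewise constant coefficients. In Section~\ref{sec5} we treat a moving endpoint and prove the two theorems.

\section{Weyl Theory of Sturm--Liouville Operators}\label{sec2}

We treat (C) and (D) together. Points of the line belong to $\bX$, and integrals are sums if $\bX=\bZ$. Put $\phi^{[1]}=p\phi'$ in case (C) and $\phi^{[1]}(n)=p(n)\phi(n+1)$ in case (D). Constants $C,\beta>0$ may depend on $H$, $E$ and the exponents $r,k$ below. They never depend on $L$, on $\eta$, or on points of $\bX$.

A \emph{solution at $z$} is a solution of the differential or difference equation $H\phi=z\phi$. Let $W(\phi,\psi)=\phi^{[1]}\psi-\phi\psi^{[1]}$. If $\phi$ and $\psi$ are solutions at $z$ and $\zeta$, then
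\begin{equation}\label{lagr}
W(\phi,\psi)(b)-W(\phi,\psi)(a)=(\zeta-z)\int_{(a,b]}\phi\psi .
\end{equation}
The transfer matrix carries $(\phi^{[1]},\phi)$ from one point to another. It is entire in $z$ and has determinant one. For real $z$ it lies in $SL(2,\bR)$, the real form of the group $SU(1,1)$ used in \cite{CGK}.

For $z$ in a bounded set, every solution satisfies
\begin{equation}\label{local}
|\phi(x)|^2+|\phi^{[1]}(x)|^2\le C\min\Big(\int_{(x-2,x]}|\phi|^2,\int_{(x,x+2]}|\phi|^2\Big).
\end{equation}
In case (D) this follows from the recurrence. In case (C) one integrates the expansion
\[
\phi(x+s)=\phi(x)+\phi^{[1]}(x)\int_x^{x+s}\frac1p+O(s^2)\big(|\phi(x)|+|\phi^{[1]}(x)|\big)
\]
in square over a short interval of fixed length.

For nonreal $z$ there are solutions $\psi_\pm$, unique up to a factor, that are square integrable near $\pm\infty$; see \cite{Te1,Te2} for this and for the Green function. For a point $c\in\bX$, which we call a \emph{cut}, define
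\[
m_\pm(c,z)=\pm\frac{\psi_\pm^{[1]}(c)}{\psi_\pm(c)},\qquad
u_z=\chi_{\le c}\frac{\psi_-}{\psi_-(c)},\qquad v_z=\chi_{>c}\frac{\psi_+}{\psi_+(c)} .
\]
We omit $c$ when it is clear. We have $u_{\bar z}=\overline{u_z}$ and $v_{\bar z}=\overline{v_z}$. With $\langle\phi,\psi\rangle=\int\phi\bar\psi$, formula \eqref{lagr} gives
\begin{equation}\label{gram}
\langle u_z,u_\zeta\rangle=\frac{m_-(z)-\overline{m_-(\zeta)}}{z-\bar\zeta},\qquad
\langle v_z,v_\zeta\rangle=\frac{m_+(z)-\overline{m_+(\zeta)}}{z-\bar\zeta}.
\end{equation}
In particular $m_\pm$ are analytic maps of the upper half-plane $\bC_+$ into itself. The kernel of $G(z)=(H-z)^{-1}$ satisfies
\begin{equation}\label{green}
G(c,c;z)=\frac{-1}{m_++m_-},\qquad G(x,y;z)=-\frac{u_z(x)v_z(y)}{m_++m_-}\quad(x\le c<y).
\end{equation}
Thus $G_c(z)=\chi_{\le c}G(z)\chi_{>c}$ has rank one, and
\begin{equation}\label{norm}
\|G_c(z)\|=\frac{\sqrt{\cT_c(z)}}{2|\im z|},\qquad \cT_c=\frac{4\im m_+\im m_-}{|m_++m_-|^2}.
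\end{equation}

Let $d$ be the distance on $\bC_+$ for the metric $|dw|/\im w$. Then
\begin{equation}\label{hyp}
\sinh\frac{d(w,w')}2=\frac{|w-w'|}{2\sqrt{\im w\im w'}},\qquad
\cosh\frac{d(w,w')}2=\frac{|w-\overline{w'}|}{2\sqrt{\im w\im w'}} .
\end{equation}
Hence $\cT_c=\cosh^{-2}\frac12d(m_+,-\overline{m_-})$ on $\bC_+$. We write $\|\cdot\|_r$ for the Schatten quasi-norms and use that $\|\cdot\|_r^r$ is subadditive for $0<r\le1$ \cite{Mc}.

\begin{lem}\label{growth}
Let $|z-E|\le3$ and $\eta=\im z>0$. For a solution $\phi$ at $z$ put $J_\phi=-\im(\phi^{[1]}\bar\phi)$, and let $a\le b$. If $J_\phi(a)\ge0$, then
\[
J_\phi(b)\ge C^{-1}e^{\beta\eta(b-a)}J_\phi(a).
\]
If $J_\phi(b)\le0$, the same holds for $-J_\phi$ with $a$ and $b$ exchanged in its arguments. Consequently
\begin{equation}\label{decay}
\|\chi_{\le a}G_b(z)\|_1+\|G_a(z)\chi_{>b}\|_1\le C\eta^{-1}e^{-\beta\eta(b-a)/2}.
\end{equation}
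\end{lem}

\begin{proof}
By \eqref{lagr}, $J_\phi(b)=J_\phi(a)+\eta\int_{(a,b]}|\phi|^2$. If $J_\phi(x)\ge0$, then \eqref{local} gives $J_\phi(x+2)\ge(1+\eta/C)J_\phi(x)$, and we iterate. The second assertion is symmetric. Finally,
\[
J_{\psi_-}(x)=\eta\int_{\le x}|\psi_-|^2,\qquad J_{\psi_+}(x)=-\eta\int_{>x}|\psi_+|^2,
\]
so \eqref{decay} follows from \eqref{green} and \eqref{norm}.
\end{proof}

Next we express $P$ by the resolvent. Assume that $E$ is not an eigenvalue, and put
\[
F_{\eta,\eta'}=-\frac1{2\pi}\int_{\eta<|y|<\eta'}G(E+iy)\,dy .
\]
This operator is the function $\frac1\pi\big(\arctan\frac{\eta}{t-E}-\arctan\frac{\eta'}{t-E}\big)$ of $H$. It is therefore self-adjoint, with norm at most $\frac12$. Let $E_0=\min(E,\inf\sigma(H))-1$, and let $\Gamma$ consist of the top, left and bottom sides of the positively oriented rectangle $[E_0,E]+i[-1,1]$. Cauchy's formula and the spectral theorem give, with strong convergence,
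\begin{equation}\label{contour}
P=P_0+\lim_{\eta\downarrow0}F_{\eta,1},\qquad P_0=-\frac1{2\pi i}\int_\Gamma G(z)\,dz .
\end{equation}

We now name the conditions on $E$ that will be used.

\begin{defn}
The energy $E$ is \emph{tame} if
\[
\rho_L(E):=\sup_{0<\eta\le1}\int_{(-L,L]}\im G(x,x;E+i\eta)\,dx=O(L\log^2L).
\]
It is \emph{right regular} if there is $m_0\in\bC_+$ with
\[
\lim_{r\downarrow0}\frac1r\int_{E-r}^{E+r}\min\big(1,|m_+(0,t+i0)-m_0|\big)\,dt=0 .
\]
\emph{Left regular} energies are defined in the same way with $m_-$.
\end{defn}

A tame energy is not an eigenvalue. At a right regular energy $m_+(0,\cdot)$ has the nontangential limit $m_0$, because its Cayley transform is the Poisson integral of its boundary values. By Lebesgue's differentiation theorem, almost every point of $\Sigma_+$ is right regular and almost every point of $\Sigma_-$ is left regular.

\begin{lem}\label{tame}
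Almost every $E\in\bR$ is tame.
\end{lem}

\begin{proof}
By \eqref{local} and \eqref{gram}, $\im m_+(x,i)=\|v_i\|^2\ge1/C$ for every cut $x$. Hence $|G(x,x;i)|\le C$. The positive harmonic function $z\mapsto\int_{(-L,L]}\im G(x,x;z)\,dx$ is therefore at most $CL$ at $z=i$. The weak type inequality for the radial maximal function of a Poisson integral gives
\[
|\{E\in[-N,N]:\rho_L(E)>\lambda\}|\le C_NL/\lambda .
\]
Take $L=2^j$ and $\lambda=2^jj^2$, apply the Borel--Cantelli lemma, and use that $\rho_L$ increases with $L$.
\end{proof}

\section{The Spectral Projection Across a Cut}\label{sec3}

Let $I=(a,b]$. The starting point is the identity
\[
K_I-K_I^2=XX^*,\qquad X=\chi_IP(1-\chi_I)=X_-+X_+,
\]
where $X_-=\chi_IP\chi_{\le a}$ and $X_+=\chi_IP\chi_{>b}$. For large $L$ we set
\[
\eta_1=\frac{\log^3L}{L},\qquad \eta_2=\frac1{\log L},\qquad Y_c=\chi_{\le c}F_{\eta_1,\eta_2}\chi_{>c}.
\]
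We first reduce $X$ to $Y_a$ and $Y_b$. Then we compute the traces associated with $Y_c$.

\subsection{Singular values}
The next lemma shows that each dyadic scale in \eqref{contour} contributes a bounded amount.

\begin{lem}\label{octave}
Let $0<r\le1$ and $0<\eta\le\eta'\le2\eta$, and let $B_1,B_2$ be multiplications by indicator functions. With $D_\eta=\{z:|z-E-\frac32i\eta|\le\eta\}$,
\[
\|B_1\chi_{\le c}F_{\eta,\eta'}\chi_{>c}B_2\|_r\le C\eta\max_{z\in D_\eta}\|B_1G_c(z)B_2\|\le 2C .
\]
Moreover, $\|\chi_{\le c}P_0\chi_{>c}\|_r\le C$.
\end{lem}

\begin{proof}
Let $M$ be the maximum; clearly $M\le2/\eta$. The function $B_1G_c(z)B_2$ is analytic near $D_\eta$, and the segment $E+i[\eta,\eta']$ lies in the concentric disc of half the radius. On this segment the function differs from its Taylor polynomial of degree $n-1$ by at most $2^{1-n}M$.

The Gauss quadrature rule with $n$ nodes integrates this polynomial exactly, and its weights are positive with sum at most $\eta$. It therefore approximates the integral over the segment within $2^{2-n}\eta M$. The approximant is a sum of $n$ operators of rank at most one. So the singular values of the integral satisfy $s_{n+1}\le2^{2-n}\eta M$ for all $n\ge0$. The segment in the lower half-plane gives the complex conjugate kernel. This proves the first assertion.

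The path $\Gamma$ has distance at least $1$ from the spectrum. For the second assertion, divide it into segments of length at most $\frac12$ and argue in the same way.
\end{proof}

\begin{prop}\label{reduce}
Let $E$ be tame, and let $I=(a,b]\subset(-L,L]$ with $b-a\ge L$. For $0<r\le1$, $k\ge1$ and large $L$ we have $\|X_\pm\|_r^r\le C\log L$, and
\begin{gather*}
\|(X_+X_+^*)^k-(Y_bY_b^*)^k\|_1+\|(X_-X_-^*)^k-(Y_a^*Y_a)^k\|_1\le C\log\log L,\\
\|(XX^*)^k-(Y_bY_b^*)^k-(Y_a^*Y_a)^k\|_1\le C\log\log L .
\end{gather*}
\end{prop}

\begin{proof}
For $0<\eta\le1$ the resolvent identity gives
\[
\|\chi_IG(E+i\eta)\|_2^2=\frac1\eta\int_I\im G(x,x;E+i\eta)\,dx\le\frac{\rho_L}\eta .
\]
It also gives $\|G(z)\chi_I\|=\|\chi_IG(z)\|\le4\|\chi_IG(E+i\eta)\|$ for $z\in D_\eta$. By Lemma~\ref{octave}, the term $F_{\eta,\eta'}$ with $\eta'\le2\eta$ therefore contributes at most $C\min(1,\eta\rho_L)^{r/2}$ to $\|X_\pm\|_r^r$. Summing over dyadic scales in \eqref{contour} yields $\|X_\pm\|_r^r\le C\log L$.

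The scales in $[\eta_2,1]$ contribute $O(\log\log L)$. So do the scales below $\eta_1$, since $\eta_1\rho_L=O(\log^5L)$. Thus
\[
\|X_+-\chi_IY_b\|_1+\|X_--\chi_IY_a^*\|_1\le C\log\log L .
\]
Divide $I$ into a left part $I_-$ and a right part $I_+$, each of length at least $L/3$. Put $Z_+=\chi_{I_+}Y_b$ and $Z_-=\chi_{I_-}Y_a^*$. By \eqref{decay},
\[
\|Y_b-Z_+\|_1+\|Y_a^*-Z_-\|_1\le C\int_{\eta_1}^{\eta_2}e^{-\beta\eta L/6}\,\frac{d\eta}\eta\longrightarrow0 .
\]
Hence $\|X_\pm-Z_\pm\|_1\le C\log\log L$.

The operators $Z_+$ and $Z_-$ have orthogonal ranges, and so do their adjoints. For $Z=Z_++Z_-$ this gives $(ZZ^*)^k=(Z_+Z_+^*)^k+(Z_-Z_-^*)^k$. All operators involved are contractions, and for contractions $\|(AA^*)^k-(BB^*)^k\|_1\le2k\|A-B\|_1$. The remaining estimates follow.
\end{proof}

\subsection{Slowly varying Weyl functions}

\begin{defn}
A family of cuts $c=c(L)$ is \emph{stable with transmission} $\cT\in[0,1]$ if, with all functions evaluated at $E+i\eta$ and primes denoting derivatives in $z$,
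\[
\delta=\delta(L):=\sup_{\eta_1\le\eta\le\eta_2}\Big(\frac{\eta|m_+'|}{\im m_+}+\frac{\eta|m_-'|}{\im m_-}+|\cT_c-\cT|\Big)\longrightarrow0 .
\]
\end{defn}

\begin{thm}\label{traces}
Let $c(L)$ be stable with transmission $\cT$. Let $Z$ be $Y_cY_c^*$ or $Y_c^*Y_c$, and let $U=1-2P$. Then for every $k\ge1$
\begin{equation}\label{moments}
\frac{\tr Z^k}{\log L}\longrightarrow\frac1\pi\int_\bR\Big(\frac{\cT}{4\cosh^2\pi\xi}\Big)^kd\xi,\qquad
\frac{\tr UZ^k}{\log L}\longrightarrow0 .
\end{equation}
\end{thm}

\begin{proof}
We treat $Z=Y_cY_c^*$. The other case follows by exchanging $u,m_-$ with $v,m_+$. We may assume $\delta\le\frac14$.

\emph{Step 1: an exact formula.} Let $\cR=[\log\eta_1,\log\eta_2]$, so that $|\cR|\sim\log L$. To a point $w=(s,\pm)$ of $\cR\times\{+,-\}$ we attach $z=E\pm ie^s$, the unit vectors $\hat u_w=u_z/\|u_z\|$ and $\hat v_w=v_z/\|v_z\|$, and the number
\[
\theta(w)=\frac{\sqrt{\im m_+(z)\im m_-(z)}}{m_+(z)+m_-(z)} .
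\]
Note that $|\theta|^2=\cT_c/4$. By \eqref{gram} and \eqref{green}, the kernel of $Y_c$ is $\frac1{2\pi}\int\theta(w)\hat u_w(x)\hat v_w(y)\,dw$. Therefore, with $w_{k+1}=w_1$,
\begin{equation}\label{cycle}
\tr Z^k=\frac1{(2\pi)^{2k}}\int\prod_{j=1}^k\theta(w_j)\overline{\theta(w_j')}\,\langle\hat v_{w_j},\hat v_{w_j'}\rangle\langle\hat u_{w_{j+1}},\hat u_{w_j'}\rangle\,dw_j\,dw_j' .
\end{equation}
The formula for $\tr UZ^k$ is the same, except that $\langle\hat u_{w_1},\hat u_{w_k'}\rangle$ is replaced by $\langle U\hat u_{w_1},\hat u_{w_k'}\rangle$.

\emph{Step 2: the factors.} Let $w,w'$ have coordinates $s,s'$, and put $\ell=|s-s'|$. Let $m_1$ and $m_2$ be the values of $m_-$ at $E+ie^s$ and $E+ie^{s'}$. Stability gives $d(m_1,m_2)\le\delta\ell$. If both signs are $+$, then by \eqref{gram}
\[
\langle\hat u_w,\hat u_{w'}\rangle=\frac{m_1-\overline{m_2}}{2i\sqrt{\im m_1\im m_2}}\cdot\frac1{\cosh(\ell/2)} .
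\]
By \eqref{hyp}, the first factor has real part in $[1,\cosh(\delta\ell/2)]$, and its imaginary part has modulus at most $\sinh(\delta\ell/2)$. If both signs are $-$, we get the complex conjugate. If the signs differ, then
\[
|\langle\hat u_w,\hat u_{w'}\rangle|=\frac{\sinh(d(m_1,m_2)/2)}{\sinh(\ell/2)}\le\frac{\sinh(\delta\ell/2)}{\sinh(\ell/2)} .
\]
The same statements hold for $\hat v$. Stability also gives $|\partial_s\log\theta|\le2\delta$. For equal signs it follows that $|\theta(w)\overline{\theta(w')}-\cT/4|\le\delta(1+\ell)$.

Define $\mathsf k(w,w')=1/\cosh(\ell/2)$ for equal signs and $\mathsf k(w,w')=0$ otherwise. We have shown that
\begin{equation}\label{factors}
\big|\langle\hat u_w,\hat u_{w'}\rangle-\mathsf k\big|+\Big|\theta(w)\overline{\theta(w')}\langle\hat v_w,\hat v_{w'}\rangle-\frac{\cT}4\mathsf k\Big|\le C\delta e^{-\ell/4}.
\end{equation}

\emph{Step 3: the first limit.} Replace the $2k$ factors in \eqref{cycle}, one at a time, by their approximations from \eqref{factors}. The total error is $O(\delta|\cR|)$. In the resulting integral all signs agree, and the two choices of sign contribute equally. Extending all variables but one from $\cR$ to $\bR$ costs $O(1)$, because of the exponential decay. What remains is $|\cR|$ times a convolution power evaluated at zero. Since $\int e^{-is\xi}/\cosh(s/2)\,ds=2\pi/\cosh\pi\xi$, we obtain
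\[
\tr Z^k=2\Big(\frac{\cT}4\Big)^k\frac{|\cR|}{2\pi}\int_\bR\frac{d\xi}{\cosh^{2k}\pi\xi}+O(1+\delta|\cR|).
\]

\emph{Step 4: the second limit.} The factor containing $U$ has modulus at most one. The other $2k-1$ factors form a chain that joins all the variables, so we may again replace them at a cost $O(\delta|\cR|)$. The operator $U$ commutes with complex conjugation. The two choices of sign thus give conjugate terms, and
\[
|\tr UZ^k|\le C\int_\cR\int_\cR e^{-|s-s'|/4}\,\big|\re\langle U\hat u_{(s,+)},\hat u_{(s',+)}\rangle\big|\,ds\,ds'+O(\delta|\cR|).
\]
By dominated convergence it suffices to prove the following claim. The real part tends to zero if $s'-s$ is fixed and the distance from $s=s(L)$ to the endpoints of $\cR$ tends to infinity.

Put $\eta=e^s$ and $\tilde H=(H-E)/\eta$. For fixed $y>0$ let $u^y=u_{E+iy\eta}/\|u_{E+i\eta}\|$. Stability gives
\[
m_-(E+iy\eta)=m_-(E+i\eta)+o\big(\im m_-(E+i\eta)\big),
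\]
and hence
\begin{equation}\label{mass}
\langle u^y,u^{y'}\rangle\longrightarrow\frac2{y+y'}=\frac1\pi\int_\bR\frac{dt}{(t-iy)(t+iy')} .
\end{equation}
For distinct $z,\zeta\in\bC_+$ we have
\[
G(\zeta)u_z=\frac{u_z-\lambda u_\zeta+(1-\lambda)v_\zeta}{z-\zeta},\qquad
\lambda=1+\frac{m_-(z)-m_-(\zeta)}{m_+(\zeta)+m_-(\zeta)} .
\]
Indeed, the right-hand side solves the required equation on both sides of $c$, and this value of $\lambda$ makes $\phi(c)$ and $\phi^{[1]}(c)$ agree for the two pieces $\phi$. For $z=E+iy\eta$ and $\zeta=E+iy''\eta$ with $y''\ne y$ we have $\lambda\to1$. Therefore
\[
\langle(\tilde H-iy'')^{-1}u^y,u^{y'}\rangle\longrightarrow\frac{2i}{(y+y')(y''+y')}
=\frac1\pi\int_\bR\frac{dt}{(t-iy'')(t-iy)(t+iy')} .
\]
Together with \eqref{mass}, this shows that the Stieltjes transform and the total mass of the spectral measure of $\tilde H$ for the vector $u^1\pm u^y$ converge to those of
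\[
\frac1\pi\Big|\frac1{t-i}\pm\frac1{t-iy}\Big|^2dt .
\]
So the spectral measures converge weakly. The limit is even and has no atom, and $U$ is the sign of $\tilde H$. Hence $\langle U(u^1\pm u^y),u^1\pm u^y\rangle\to0$. Subtracting gives $\re\langle Uu^1,u^y\rangle\to0$. With $y=e^{s'-s}$ and $\|u^y\|^2\to1/y$, this is the claim.
\end{proof}

\section{Concrete Examples}\label{sec4}

\subsection{A fixed cut}

\begin{lem}\label{fixed}
Assume that $m_\pm(0,\cdot)$ have finite nontangential limits at $E$, and that $E\in\Sigma_+$. Then \eqref{moments} holds for $c=0$ with $\cT=\cT(E)$.
\end{lem}

\begin{proof}
Suppose that both limits are nonreal. Cauchy's estimate on the disc $|z-E-i\eta|\le\eta/2$ gives $\eta|m_\pm'(E+i\eta)|\to0$. The cut is therefore stable, and Theorem~\ref{traces} applies.

If the limit of $m_-$ is real, then $\cT_0(E+i\eta)\to0=\cT(E)$. By \eqref{norm},
\[
\|Y_0\|_1\le\frac1{2\pi}\int_{\eta_1}^{\eta_2}\sqrt{\cT_0(E+i\eta)}\,\frac{d\eta}\eta=o(\log L).
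\]
So both limits in \eqref{moments} are zero, as required.
\end{proof}

\subsection{Piecewise constant coefficients}
Consider case (C) with $V=0$ and a step function $p$ with values $p_0,\dots,p_n$ from left to right. Put $q_j=p_j^{-1/2}$. As in \cite[Sec.~3]{CGK}, let $\Phi^+$ be the solution that equals $e^{iq_n\sqrt zx}$ far to the right, and $\Phi^-$ the solution that equals $e^{-iq_0\sqrt zx}$ far to the left. The function $\kappa$ of that paper is given by
\[
|W(\Phi^+,\Phi^-)|^2=4E\,\kappa(\sqrt E)\qquad(z=E>0),
\]
and it satisfies $\kappa\ge1/(q_0q_n)$.

\begin{prop}\label{step}
Every $E>0$ is tame, right regular and left regular, and
\[
\cT(E)=\frac1{q_0q_n\kappa(\sqrt E)} .
\]
\end{prop}

\begin{proof}
For $z\in\bC_+$ we may take $\psi_\pm=\Phi^\pm$. At $z=E$ we have $|W(\Phi^+,\overline{\Phi^+})|=2\sqrt E/q_n$ and $|W(\Phi^-,\overline{\Phi^-})|=2\sqrt E/q_0$. So $m_\pm(0,\cdot)$ extend continuously to $(0,\infty)$ with nonreal values, which gives regularity. Moreover,
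\[
\cT(E)=\frac{|W(\Phi^+,\overline{\Phi^+})|\,|W(\Phi^-,\overline{\Phi^-})|}{|W(\Phi^+,\Phi^-)|^2},
\]
which is the stated formula. Finally, $|G(x,x;z)|=|\Phi^+(x)\Phi^-(x)/W(\Phi^+,\Phi^-)|$. On the two unbounded intervals of constancy the numerator is a constant plus a non-increasing exponential. So $G(x,x;z)$ is bounded for $x\in\bR$ and $z\in E+i(0,1]$, and $\rho_L=O(L)$.
\end{proof}

The proof of Theorem~\ref{main} uses no other properties of $E$. For these operators the theorem therefore holds at every $E>0$. For instance, the choice $f(t)=t(1-t)$ gives
\[
\tr\big(K_{(0,L]}-K_{(0,L]}^2\big)\sim\frac1{2\pi^2}\Big(1+\frac1{q_0q_n\kappa(\sqrt E)}\Big)\log L .
\]

\section{The Landau--Widom Law on the Absolutely Continuous Spectrum}\label{sec5}

\subsection{A moving cut}
The following proposition is the main step. It makes no assumption on the left half-line or on the size of the transfer matrices.

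\begin{prop}\label{moving}
If $E$ is right regular, then the family $c(L)=L$ is stable with transmission $1$. If $E$ is left regular, the same holds for $c(L)=-L$.
\end{prop}

\begin{proof}
We prove the first assertion; the second is symmetric. Let $m_0\in\bC_+$ be as in the definition of right regularity.

\emph{Step 1: a comparison medium.} Let $\phi$ be the solution at $z$ with $\phi(0)=1$ and $\phi^{[1]}(0)=\overline{m_0}$. Then $J_\phi(x)\ge J_\phi(0)=\im m_0>0$ for $x\ge0$ and $\im z\ge0$. Hence
\[
n(x,z)=-\phi^{[1]}(x)/\phi(x)
\]
is analytic for $z\in\bC_+$ and continuous up to $\bR$, with $\im n=J_\phi/|\phi|^2>0$. It is the left Weyl function that we would obtain if the left half-line had the constant Weyl function $-\overline{m_0}$.

For real $t$, the transfer matrix from $0$ to $L$ acts on the ratio $\psi^{[1]}/\psi$ as an isometry of $\bC_+$. It sends $m_+(0,t+i0)$ to $m_+(L,t+i0)$. Since it is real, it also sends $m_0$ to $-\overline{n(L,t)}$. Therefore
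\begin{equation}\label{invariance}
d\big(m_+(L,t+i0),-\overline{n(L,t)}\big)=d\big(m_+(0,t+i0),m_0\big)=:d_0(t)
\end{equation}
for $t\in\Sigma_+$. The right-hand side does not depend on $L$. We set $d_0=\infty$ outside $\Sigma_+$.

\emph{Step 2: from real to complex energies.} Let $D$ be the Poisson integral of $\min(\pi,d_0)$. By right regularity, $D(z)\to0$ as $z\to E$ nontangentially.

Fix $z_0\in\bC_+$. Choose an automorphism $M$ of $\bC_+$ that takes $m_+(L,z_0)$ and $-\overline{n(L,z_0)}$ to $ie^{i\vartheta}$ and $ie^{-i\vartheta}$, where $0\le\vartheta<\pi/2$. The function
\[
z\longmapsto\arg M\big(m_+(L,z)\big)-\arg M\big(-\overline{n(L,z)}\big)
\]
is harmonic on $\bC_+$ and bounded by $\pi$. We have $|\arg w-\arg w'|\le d(w,w')$ for $w,w'\in\bC_+$. By \eqref{invariance}, the boundary values of this function are thus bounded by $\min(\pi,d_0)$. It follows that $2\vartheta\le D(z_0)$. By \eqref{hyp},
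\begin{equation}\label{first}
\sinh\tfrac12d\big(m_+(L,z_0),-\overline{n(L,z_0)}\big)=\tan\vartheta\le\tan\tfrac12D(z_0).
\end{equation}

\emph{Step 3: removing the comparison.} Let $\eta_1\le\eta\le\eta_2$, and let $z$ lie in the disc $B_\eta=\{|z-E-i\eta|\le\eta/2\}$. By \eqref{hyp}, for $x\ge0$,
\[
\sinh\tfrac12d\big(n(x,z),m_-(x,z)\big)=\frac{|W(\phi,\psi_-)|}{2\sqrt{J_\phi(x)J_{\psi_-}(x)}} .
\]
The numerator does not depend on $x$. At $x=0$ we have $n=-\overline{m_0}$, and the Schwarz--Pick lemma gives $d(m_-(0,z),m_-(0,E+i))\le C+\log(1/\eta)$. So the expression is at most $C\eta^{-1/2}$ at $x=0$. By Lemma~\ref{growth}, its value at $x=L$ is at most
\[
C\eta^{-1/2}e^{-\beta\eta L/2}\le CL^{1/2}e^{-(\beta/2)\log^3L}.
\]
The map $w\mapsto-\bar w$ is an isometry of $\bC_+$. Combining the last bound with \eqref{first} and $\eta_2\to0$, we obtain
\[
\Delta:=\sup_{\eta_1\le\eta\le\eta_2}\ \max_{z\in B_\eta}d\big(m_+(L,z),-\overline{m_-(L,z)}\big)\longrightarrow0 .
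\]
In particular $\cT_L(E+i\eta)\to1$ uniformly for $\eta_1\le\eta\le\eta_2$.

\emph{Step 4: the derivatives.} Put $y_\pm=\im m_\pm(L,E+i\eta)$. Harnack's inequality gives $\im m_\pm\le3y_\pm$ on $B_\eta$. By \eqref{hyp},
\[
|m_++\overline{m_-}|\le6\sqrt{y_+y_-}\,\sinh(\Delta/2)\qquad\text{on }B_\eta .
\]
The function $m_++\overline{m_-}$ is harmonic. Its Fourier coefficients of order $1$ and $-1$ on $\partial B_\eta$ are $\frac\eta2m_+'$ and $\frac\eta2\overline{m_-'}$, evaluated at the center. Since $e^{-\Delta}\le y_+/y_-\le e^\Delta$, we conclude that
\[
\eta\,|m_\pm'(L,E+i\eta)|\le12e^{\Delta/2}\sinh(\Delta/2)\,y_\pm .
\]
This proves stability.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
After discarding a null set, we may assume three things. The energy $E$ is tame, by Lemma~\ref{tame}. The functions $m_\pm(0,\cdot)$ have finite nontangential limits at $E$. And $E$ is right regular if it lies in $\Sigma_+$, and left regular if it lies in $\Sigma_-$.

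Let $f$ be admissible with exponent $\alpha$. Proposition~\ref{reduce} gives
\begin{equation}\label{apriori}
\tr(K_I-K_I^2)^{\alpha/2}=\|X\|_\alpha^\alpha\le C\log L
\end{equation}
for $I=(-L,L]$ and for $I=(0,L]$. This proves (4).

For (1) and (2) write $I=(a,b]$. By Proposition~\ref{moving}, Theorem~\ref{traces} and Lemma~\ref{fixed}, the limits \eqref{moments} hold at both endpoints. The transmission is $\cT^{(b)}=1$ at $b$. At $a$ it is $\cT^{(a)}=1$ in case (1) and $\cT^{(a)}=\cT(E)$ in case (2). Now
\[
\tr(K_I-K_I^2)^k=\tr(XX^*)^k,\qquad\tr(1-2K_I)(K_I-K_I^2)^k=\tr U(XX^*)^k .
\]
Proposition~\ref{reduce} therefore yields
\begin{equation}\label{final}
\frac{\tr f(K_I)}{\log L}\longrightarrow\cA_f(\cT^{(a)})+\cA_f(\cT^{(b)})
\end{equation}
for $f(t)=(t(1-t))^k$ and for $f(t)=(1-2t)(t(1-t))^k$, $k\ge1$. These functions span the polynomials that vanish at $0$ and $1$.

For an admissible $f$ and $\varepsilon>0$ there is such a polynomial $g$ with
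\[
|f(t)-g(t)|\le\varepsilon\,(t(1-t))^{\alpha/2}.
\]
To find it, cut off $f$ near $0$ and $1$, divide by $t(1-t)$, and apply the Weierstrass theorem. By \eqref{apriori}, replacing $f$ by $g$ changes the left side of \eqref{final} by $O(\varepsilon)$. The right side also changes by $O(\varepsilon)$. Hence \eqref{final} holds for $f$, which proves (1) and (2).

For (3) assume $E\in\Sigma_+$; the other case is symmetric. Write $h(t)=g(t(1-t))$, where $g$ is increasing on $[0,\frac14]$. Since $XX^*=X_+X_+^*+X_-X_-^*$, the min-max principle gives
\[
S((-L,L])=\tr g(XX^*)\ge\tr g(X_+X_+^*).
\]
Propositions~\ref{reduce} and \ref{moving} and Theorem~\ref{traces} give the limit of $\tr(X_+X_+^*)^k/\log L$ for every $k\ge1$. The same approximation as above shows that $\tr g(X_+X_+^*)/\log L\to\cA_h(1)=\frac16$. \qed

\subsection{Decaying solutions}
For Theorem~\ref{erg} we also need a criterion for bounded entanglement.

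\begin{lem}\label{area}
Assume that $E$ is not an eigenvalue, and that $m_\pm(0,\cdot)$ have finite nontangential limits at $E$ with nonzero sum. If some nontrivial solution at $E$ is square integrable on $(0,\infty)$, then $\|\chi_{\le0}P\chi_{>0}\|_r<\infty$ for all $0<r\le1$.
\end{lem}

\begin{proof}
Let $\psi$ be such a solution; we may take it real. By \eqref{local}, $W(v_z,\psi)$ vanishes at $+\infty$. Thus \eqref{lagr} and \eqref{gram} give, for $z\in D_\eta$,
\[
|m_+(z)\psi(0)-\psi^{[1]}(0)|\le|z-E|\,\|v_z\|\,\|\chi_{>0}\psi\|\le C\sqrt{\eta\im m_+(z)} .
\]
The right side tends to zero with $\eta$. So $\psi(0)\ne0$, since otherwise $\psi^{[1]}(0)=0$ as well. Taking imaginary parts, we get $\im m_+(z)\le C\eta$. Hence $\cT_0(z)\le C\eta$ on $D_\eta$ for small $\eta$. By \eqref{norm} and Lemma~\ref{octave},
\[
\|\chi_{\le0}F_{\eta,2\eta}\chi_{>0}\|_r^r\le C\eta^{r/2}.
\]
This is summable over the dyadic scales in \eqref{contour}.
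\end{proof}

\subsection{Proof of Theorem~\ref{erg}}
We use Kotani's theorem \cite{Ko,Si} in the following form: for almost every $E$ with $\gamma(E)=0$, almost surely
\[
m_+(0,E+i0)=-\overline{m_-(0,E+i0)}\in\bC_+ .
\]
For such $(E,\omega)$ we have $E\in\Sigma_+\cap\Sigma_-$ and $\cT(E)=1$. The conditions imposed on $E$ in the proof of Theorem~\ref{main} are jointly measurable in $(E,\omega)$, and for each $\omega$ they hold at almost every $E$. Part (1) therefore follows from that theorem and Fubini's theorem.

If $\gamma(E)>0$, the multiplicative ergodic theorem almost surely provides a solution that decays exponentially at $+\infty$. For each $\omega$ the other hypotheses of Lemma~\ref{area} hold at almost every $E$, by the theorems of Fatou and Luzin--Privalov. So for almost every $E$ with $\gamma(E)>0$,
\[
N(\omega)=\|\chi_{\le0}P_\omega\chi_{>0}\|_\alpha^\alpha
\]
is almost surely finite for all $\alpha\in(0,1]$. If $f$ is admissible with exponent $\alpha$ and $I=(a,b]$, then
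\[
|\tr f(K_I)|\le C\|X\|_\alpha^\alpha\le C\big(N(\sigma^a\omega)+N(\sigma^b\omega)\big).
\]
Both terms on the right have the same distribution as $N$. This proves (2). \qed

\begin{rem*}
The exceptional set of energies cannot be omitted. At the bottom of the spectrum of $-d^2/dx^2$ the Lyapunov exponent vanishes, but $P=0$. The random dimer model has no absolutely continuous spectrum, but for weak disorder its entropy grows at least logarithmically at a critical energy \cite{MPS}. Our argument is one-dimensional, because it relies on the rank of $G_c(z)$. It does not address the corresponding question in higher dimensions.
\end{rem*}

\begin{thebibliography}{99}
\bibitem{Av} A. Avila, On the Kotani--Last and Schr\"odinger conjectures, J. Amer. Math. Soc. 28 (2015), 579--616.
\bibitem{BT} B. Beckermann and A. Townsend, On the singular values of matrices with displacement structure, SIAM J. Matrix Anal. Appl. 38 (2017), 1227--1248.
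\bibitem{BP} S. V. Breimesser and D. B. Pearson, Asymptotic value distribution for solutions of the Schr\"odinger equation, Math. Phys. Anal. Geom. 3 (2000), 385--403.
\bibitem{CMV} P. Calabrese, M. Mintchev and E. Vicari, Entanglement entropy of quantum wire junctions, J. Phys. A 45 (2012), 105206.
\bibitem{CGK} M. J. Celiz, K. Gr\"ochenig and A. Klotz, Spectral subspaces of Sturm--Liouville operators and variable bandwidth, arXiv:2304.07811.
\bibitem{DK} P. Deift and R. Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, Comm. Math. Phys. 203 (1999), 341--347.
\bibitem{ELS} B. Eichinger, M. Luki\'c and B. Simanek, An approach to universality using Weyl $m$-functions, arXiv:2108.01629.
\bibitem{EP} V. Eisler and I. Peschel, Entanglement in fermionic chains with interface defects, Ann. Phys. (Berlin) 522 (2010), 679--690.
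\bibitem{EPS} A. Elgart, L. Pastur and M. Shcherbina, Large block properties of the entanglement entropy of free disordered fermions, J. Stat. Phys. 166 (2017), 1092--1127.
\bibitem{FP} R. L. Frank and A. Pushnitski, The spectral density of a difference of spectral projections, Comm. Math. Phys. 338 (2015), 1153--1179.
\bibitem{GKMO} M. Gebert, H. K\"uttler, P. M\"uller and P. Otte, The exponent in the orthogonality catastrophe for Fermi gases, J. Spectr. Theory 6 (2016), 643--683.
\bibitem{GK} K. Gr\"ochenig and A. Klotz, What is variable bandwidth?, Comm. Pure Appl. Math. 70 (2017), 2039--2083.
\bibitem{JK} B.-Q. Jin and V. E. Korepin, Quantum spin chain, Toeplitz determinants and the Fisher--Hartwig conjecture, J. Stat. Phys. 116 (2004), 79--95.
\bibitem{Ko} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984, 225--247.
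\bibitem{LW} H. J. Landau and H. Widom, Eigenvalue distribution of time and frequency limiting, J. Math. Anal. Appl. 77 (1980), 469--481.
\bibitem{LSS} H. Leschke, A. V. Sobolev and W. Spitzer, Scaling of R\'enyi entanglement entropies of the free Fermi-gas ground state: a rigorous proof, Phys. Rev. Lett. 112 (2014), 160403.
\bibitem{Mc} C. A. McCarthy, $c_p$, Israel J. Math. 5 (1967), 249--271.
\bibitem{MPS} P. M\"uller, L. Pastur and R. Schulte, How much delocalisation is needed for an enhanced area law of the entanglement entropy?, Comm. Math. Phys. 376 (2020), 649--679.
\bibitem{MS1} P. M\"uller and R. Schulte, Stability of the enhanced area law of the entanglement entropy, Ann. Henri Poincar\'e 21 (2020), 3639--3658.
\bibitem{MS2} P. M\"uller and R. Schulte, Stability of a Szeg\H{o}-type asymptotics, J. Math. Phys. 64 (2023), 022101.
\bibitem{PSh} L. Pastur and M. Shamis, Area law for the entanglement entropy of free fermions in nonrandom ergodic field, preprint.
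\bibitem{PSl} L. Pastur and V. Slavin, Area law scaling for the entropy of disordered quasifree fermions, Phys. Rev. Lett. 113 (2014), 150404.
\bibitem{PfS} B. Pfirsch and A. V. Sobolev, Formulas of Szeg\H{o} type for the periodic Schr\"odinger operator, Comm. Math. Phys. 358 (2018), 675--704.
\bibitem{Re} C. Remling, The absolutely continuous spectrum of Jacobi matrices, Ann. of Math. (2) 174 (2011), 125--171.
\bibitem{Si} B. Simon, Kotani theory for one dimensional stochastic Jacobi matrices, Comm. Math. Phys. 89 (1983), 227--234.
\bibitem{Te1} G. Teschl, Jacobi Operators and Completely Integrable Nonlinear Lattices, Amer. Math. Soc., 2000.
\bibitem{Te2} G. Teschl, Mathematical Methods in Quantum Mechanics, 2nd ed., Amer. Math. Soc., 2014.
\end{thebibliography}
\end{document}
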